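\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}

\title{Quantization of coisotropic branes in cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
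\begin{document}
\maketitle

\begin{abstract}
We quantize, non-perturbatively, the (rank 1) generalized complex branes on a cotangent bundle $T^*M$, that is, the coisotropic A-branes of Kapustin and Orlov. Let $\B$ be a closed brane which satisfies a topological grading condition and whose Lie algebroid cohomology group $H^2(\B)$ vanishes. For every large level $k$ we construct from $\B$ a flat superconnection of finite rank on $M$, and hence a proper module over the wrapped Fukaya category of $T^*M$. Its endomorphisms are controlled by $H^\bullet(\B)$, and branes with disjoint supports give orthogonal objects. As an application, we prove that such a brane meets every cotangent fiber and cannot be displaced by a Hamiltonian isotopy. In particular, there are no such branes in $\R^{2n}$.
\end{abstract}

\section{Introduction}

Let $M$ be a closed manifold, and $Z\subset T^*M$ a closed connected Lagrangian submanifold. A standard way to study $Z$ is to trade it for a linear object on $M$: as $x$ varies, the Floer complexes of $Z$ with the fibers $T_x^*M$ fit together into a local system of complexes. Such local systems are the modules over the wrapped Fukaya category of $T^*M$ \cite{Ab}. Those with finite-dimensional fiber cohomology can be described as graded vector bundles with a flat superconnection \cite{BS}. For exact Lagrangians one has the following result \cite{FSS,Na,Ab2}.

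\begin{theorem}\label{exact}
A closed exact Lagrangian $Z\subset T^*M$ with vanishing Maslov class determines a local system $V$ on $M$ with $\Ext^\bullet(V,V)\cong H^\bullet(Z;\C)$.
\end{theorem}

Without exactness, Floer theory is obstructed by holomorphic discs. If the Maslov class vanishes, the obstructions lie in $H^2(Z)$. This leads to the following relative of Gromov's theorem \cite{Gr}, due to Fukaya, Oh, Ohta and Ono \cite{FOOO}.

\begin{theorem}\label{fooo}
There is no closed spin Lagrangian $Z\subset\R^{2n}$ with vanishing Maslov class and $H^2(Z;\C)=0$.
\end{theorem}

Our aim is to prove versions of both theorems for the branes of generalized complex (GC) geometry \cite{G}. On a symplectic manifold these are the branes of Kapustin and Orlov \cite{KO}: pairs $\B=(Z,\cL)$, where $Z$ is coisotropic and the curvature of the line bundle $\cL$ makes the characteristic foliation transversely holomorphic. Kapustin and Orlov argued that such branes belong in an enlarged Fukaya category, and asked how their morphisms should be defined. In the classical limit, the endomorphisms of $\B$ should be its Lie algebroid cohomology $H^\bullet(\B)$ \cite{KO,KL}. These groups also control deformations. Collier \cite{Co} proved that $H^1(\B)$ parameterizes first-order deformations modulo Hamiltonian symmetries, and that a brane with locally trivializable deformations is unobstructed if $H^2(\B)=0$.

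No Floer theory for general coisotropic branes is available; see \cite[\S3.5]{Ku} and the introduction of \cite{LYY}. Morphism spaces have been constructed for tori, for toric varieties, and for semi-affine branes in torus fibrations \cite{AZ,ACHRW,BG,CLLSY}. For more general branes, Leung, Yau and Ye \cite{LYY} construct the formal deformation of the endomorphism sheaf predicted by Gukov and Witten \cite{GW}. A formal construction does not see holomorphic discs, and so does not by itself lead to statements like Theorem \ref{fooo}.

We now describe the results. If $\B$ is a brane on $T^*M$ and $k$ is a positive integer, then dilating $Z$ by $k$ and replacing $\cL$ by $\cL^k$ gives another brane. We call $k$ the \emph{level}. A \emph{quantization} of $\B$ (Definition \ref{defquant}) is a sequence $V_k$ of flat superconnections of finite rank on $M$, one for each large level, whose semiclassical symbol cuts out $\B$. The role of the Maslov class is played by a class in $K^1(Z)$, and we call $\B$ \emph{stably graded} if this class vanishes (Definition \ref{defgraded}).

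\begin{theorem}\label{main}
Every closed, stably graded brane $\B=(Z,\cL)$ on $T^*M$ with $H^2(\B)=0$ admits a quantization. Every quantization $(V_k)$ of $\B$ has the following properties for large $k$.
\begin{enumerate}
\item We have $\dim\Ext^q(V_k,V_k)\le\dim H^q(\B)$ for all $q$, with equality for $q\le2$. In particular $\Ext^0(V_k,V_k)=\C$.
\item Let $x$ be a regular value of $Z\to M$, and $\Sigma=Z\cap T_x^*M$. The fiber of $V_k$ at $x$ has Euler characteristic
\[\pm\int_\Sigma e^{kc_1(\cL)+c/2}\hat A(\Sigma),\]
where $c$ is the class of a spin$^c$ structure determined by the construction.
\item If $(V'_k)$ is a quantization of a brane whose support is disjoint from $Z$, then $\Ext^\bullet(V_k,V_k')=0$.
\end{enumerate}
Moreover, for every Hamiltonian diffeomorphism $\varphi$, the branes $\B$ and $\varphi(\B)$ admit homotopy equivalent quantizations.
\end{theorem}

Thus, at large level, these branes give objects of a dg category with finite-dimensional $\Ext$ groups, and this category also contains the objects of Theorem \ref{exact}. No polarization or symmetry is assumed, and the characteristic foliation is arbitrary. Because the $V_k$ are exactly flat, and not just flat to all orders in $1/k$, the theorem has consequences in symplectic topology.

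\begin{theorem}\label{rigid}
Let $\B=(Z,\cL)$ be a closed, stably graded brane on $T^*M$ with $H^2(\B)=0$.
\begin{enumerate}
\item $Z$ meets every cotangent fiber. In particular, $\R^{2n}$ contains no such brane.
\item $Z\cap\varphi(Z)\neq\emptyset$ for every Hamiltonian diffeomorphism $\varphi$.
\item If $M$ is simply connected, then $\int_\Sigma\hat A(\Sigma)=\pm1$, and so $\dim Z-\dim M$ is divisible by $4$. In particular, every such brane on $T^*S^3$ is Lagrangian.
\end{enumerate}
\end{theorem}

The proof uses no holomorphic curves. We cut out $\B$ by complex first-class constraints in an auxiliary phase space, and quantize these to get a superconnection with curvature $O(k^{-\infty})$. The main step shows that its endomorphism complex, modulo $O(k^{-\infty})$, is governed by $H^\bullet(\B)$. This gives a spectral gap of polynomial size in degree two, which lets us remove the remaining curvature.

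Several ingredients are borrowed. The BFV complex and its quantization follow \cite{St,Sch,BHW}, and the use of Koszul complexes of complex constraints goes back to \cite{BdMG}. Lemma \ref{hermitian} is a linear, Hermitian form of the existence theorems for generating functions \cite{Si,La}. Attaching linear objects on $M$ to Lagrangians by Witten deformation \cite{Wi} or by microlocal methods is an idea found in \cite{BrS,Ta,Gu,Ts}. The recovery of instanton corrections from a Maurer--Cartan equation is studied in \cite{CLM}.

Our results are limited to cotangent bundles, and stable grading is a stronger condition than the vanishing of the Maslov class. The construction also involves choices. We do not determine how $V_k$ depends on them, nor do we compare $V_k$ with the Floer-theoretic object when $Z$ is Lagrangian.

\subsection{Organization of the paper}
In \S\ref{branes} we collect definitions, and in \S\ref{example} we give non-Lagrangian examples satisfying our hypotheses. In \S\ref{models} we present a stably graded brane by constraints, and in \S\ref{formal} we quantize the constraints formally. The analysis of the endomorphism complex is in \S\ref{analysis}. In \S\ref{proofs} we prove Theorems \ref{main} and \ref{rigid}. The appendix contains the proof of Lemma \ref{hermitian}.

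\section{Branes and flat superconnections}\label{branes}

\subsection{Basic definitions}
Throughout, $M$ is closed and connected, of dimension $n$. We write $\pi:X=T^*M\to M$ for the projection, and $\omega=dp\wedge dx$. A unitary connection on a line bundle is written locally as $d-iA$, and $F=dA$ is its curvature form.

\begin{definition}
A \emph{closed brane} on $X$ is a pair $\B=(Z,\cL)$, where $Z\subset X$ is a closed connected coisotropic submanifold and $\cL$ is a Hermitian line bundle with unitary connection on $Z$. We require that $F$ and $\omega|_Z$ have the same kernel, and that $(\omega^{-1}F)^2=-1$ on the quotient of $TZ$ by this kernel.
\end{definition}

It follows that $\dim Z=n+2m$ for some $m\ge0$, and that the closed form $\Omega=F+i\omega|_Z$ has constant complex rank $2m$. Its kernel $l\subset T_\C Z$ is involutive of rank $n$, and
\begin{equation}\label{lprops}
l+\bar l=T_\C Z,\qquad l\cap\bar l=(T_\C Z)^\omega,\qquad \omega(l,\bar l)=0.
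\end{equation}
The last identity holds because $F=-i\omega$ and $F=i\omega$ both hold on $l\times\bar l$.

The groups $H^\bullet(\B)$ are the cohomology of the Lie algebroid complex $C^\infty(\Lambda^\bullet l^\vee)$. This complex is elliptic, so they are finite dimensional. They compute the cohomology of the sheaf of leafwise constant, transversely holomorphic functions, so $H^0(\B)=\C$ by the maximum principle.

A metric on $M$ splits $TX$ into horizontal and vertical Lagrangian subbundles. We write $u=(x(u),p(u))\in T_\C M\oplus T_\C^*M$ accordingly. The Hermitian form $i\omega(u,\bar u')$ on $T_\C X$ has signature $(n,n)$, and by (\ref{lprops}) the subbundle $l$ is maximal isotropic for it. So is the horizontal subbundle.

\begin{definition}\label{defgraded}
The brane $\B$ is \emph{stably graded} if, for some $j$, the subbundle $l\oplus\C^j$ of $T_\C X|_Z\oplus\C^j\oplus(\C^j)^\vee$ is homotopic to $T_\C M\oplus\C^j$ through maximal isotropic subbundles.
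\end{definition}

\begin{rem}
Maximal isotropic subspaces are graphs of unitary maps, so this condition is the vanishing of a class in $K^1(Z)$. The determinant of this class is the Maslov class of \cite{KL2}. The condition is preserved by products and by Hamiltonian isotopies. It holds if $Z$ is Lagrangian with trivial stable Gauss map. It also holds if $l$ is transverse to the vertical subbundle, as one sees by scaling $p$ to zero.
\end{rem}

We use the grading only through the following lemma. Hermitian forms are linear in the first variable.

\begin{lemma}\label{hermitian}
If $\B$ is stably graded, there is a Hermitian form $h$ on a bundle $\nu_0=\pi^*T_\C M\oplus\C^a$ over $Z$ with the following property. If $u\in l$ and $e\in\C^a$ satisfy
\[h\big((x(u),e),(x',e')\big)=p(u)(\bar x')\quad\text{for all }(x',e')\in\nu_0,\]
then $u=0$ and $e=0$.
\end{lemma}

\subsection{Flat superconnections}
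A \emph{superconnection} on a $\mathbb Z$-graded vector bundle $V$ of finite rank over $M$ is an operator $\bA$ of total degree one on $\Omega^\bullet(M;V)$ satisfying the Leibniz rule. It is \emph{flat} if $\bA^2=0$. In that case its component of form degree zero makes each fiber a complex. For two flat superconnections, $\Ext^\bullet(V,V')$ denotes the cohomology of $\Omega^\bullet(M;\Hom(V,V'))$.

We need the following standard facts \cite{BL,BS}. The fiberwise cohomology $\mathcal H$ of $V$ is a graded local system, and there is a spectral sequence
\begin{equation}\label{ss}
H^i(M;\End^j\mathcal H)\Longrightarrow\Ext^{i+j}(V,V).
\end{equation}
The pullbacks of a flat superconnection along homotopic maps are homotopy equivalent.

\section{Example: hyperbolic three-manifolds}\label{example}

Let $G=SL_2(\C)$, let $T\subset SU(2)$ be the diagonal circle, and let $M=\Gamma\backslash G/SU(2)$ be a closed hyperbolic three-manifold. Let $\beta$ be the upper left entry of $g^{-1}dg$. The form $\operatorname{Re}\beta$ embeds $Z=\Gamma\backslash G/T$ in $T^*M$ as a cosphere bundle. The form $\operatorname{Im}\beta$ is a connection on the circle bundle $\Gamma\backslash G\to Z$. We take for $\cL$ the associated line bundle with $F=-d\operatorname{Im}\beta$.

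Then $\Omega=i\,d\beta$ is locally the pullback of the holomorphic symplectic form on the space of geodesics $G/T_\C$. Hence $\B=(Z,\cL)$ is a five-dimensional brane. We have $l=(\mathfrak g^{0,1}\oplus\mathfrak h^{1,0})/\mathfrak t_\C$, where $\mathfrak h$ is the diagonal subalgebra of $\mathfrak g$. This is transverse to the fibers of $Z\to M$, so $\B$ is stably graded.

By the same transversality, $C^\infty(\Lambda^\bullet l^\vee)$ is the de Rham complex of $M$ with values in the flat bundle of functions on the fibers. The matrix coefficients of $\mathrm{Sym}^{2j}\C^2$ on $G/T_\C$ are annihilated by $l$, and they restrict on each fiber to the spherical harmonics of degree $j$. The projections onto these harmonics therefore commute with the differential and with its adjoint. Hodge theory gives
\[H^\bullet(\B)=\bigoplus_{j\ge0}H^\bullet(M;\mathrm{Sym}^{2j}\C^2)=H^\bullet(M;\C),\]
where the terms with $j>0$ vanish by \cite[VII.6.7]{BW}. So our hypotheses hold whenever $M$ is a rational homology sphere. Products of these branes give examples for every $m\ge1$.

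\begin{rem}
This example shows why the level should be large. At level one, the quantization of a fiber $S^2$ proposed in \cite{GW} is one dimensional. A rank one local system on a rational homology sphere is unitary, so it is also the object attached to the zero section with a unitary flat bundle. The zero section is disjoint from $Z$. Hence, at level one, this proposal is incompatible with the orthogonality of disjoint branes.
\end{rem}

\section{Presenting a brane by constraints}\label{models}

Let $P$ be a closed manifold of dimension $N$, and $\cL_P$ a Hermitian line bundle on $P$ with unitary connection $\nabla$. Let $Y=T^*P$, with coordinates $(y,\eta)$. The pullback of $\cL_P$ to $Y$, with connection $\nabla-i\eta\,dy$, has curvature $\omega_Y=d\eta\wedge dy+F_P$, which is symplectic. We write $\{\ ,\ \}$ for $-i$ times the Poisson bracket of $\omega_Y$, so that $\{\eta,y\}=-i$. We apply it fiberwise on $W=M\times Y$.

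\begin{definition}\label{defmodel}
A \emph{model} of $\B$ consists of $(P,\cL_P)$ together with:
\begin{enumerate}
\item a map $v:Z\to Y$ which pulls the above bundle with connection back to $\cL$, and such that $(\pi,v)$ embeds $Z$ in $W$;
\item a complex vector bundle $\nu$ on $P$, and a section $s$ of its pullback to a neighborhood $U\subset W$ of $Z$, vanishing transversally and exactly on $Z$;
\item a section $\theta$ of $T^*_\C M$ over $U$, with $\theta(z)=z\in T^*M$ for each $z\in Z$.
\end{enumerate}
We require that
\begin{equation}\label{firstclass}
\{s_a,s_{a'}\},\qquad d_Ms_a+\{\theta,s_a\},\qquad d_M\theta+\tfrac12\{\theta,\theta\}
\end{equation}
have coefficients in the ideal $(s)$ generated by the local components $s_a$ of $s$.
\end{definition}

The rank of $\nu$ is $r=N-m$. Give $S=X\times Y$ the nondegenerate closed complex form $\Omega_S=i\omega+\omega_Y$. Its restriction to $Z\subset S$ is $\Omega$. Condition (\ref{firstclass}) says that the ideal generated by the $\theta_j-p_j$ and the $s_a$ is closed under the Poisson bracket of $\Omega_S$.

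Let $K\subset T_\C U$ be spanned by the vector fields $\partial_{x_j}+\{\theta_j,\cdot\}$ and $\{s_a,\cdot\}$. Write $\ker ds\subset T_\C W|_Z$ for the common kernel of the complex forms $ds_a$.

\begin{lemma}\label{K}
Along $Z$, the bundle $K$ has rank $n+r$, and
\[K\cap T_\C Z=l,\qquad K+T_\C Z=\ker ds,\qquad K+\bar K=T_\C W.\]
\end{lemma}
\begin{proof}
The common kernel $C\subset T_\C S|_Z$ of the $d(\theta_j-p_j)$ and the $ds_a$ is coisotropic of codimension $n+r$, and contains $T_\C Z$. Projection to $T_\C W$ identifies $C$ with $\ker ds$ and $C^\perp$ with $K$. The quotient $C/C^\perp$ has dimension $2m$, which is the rank of $\Omega$. Hence $T_\C Z\to C/C^\perp$ is onto, with kernel $l$. Finally, $K+\bar K$ contains $l+\bar l=T_\C Z$. It therefore contains $\ker ds+\overline{\ker ds}$, which is $T_\C W$ by transversality.
\end{proof}

\begin{proposition}\label{modelexists}
Every closed, stably graded brane has a model.
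\end{proposition}
\begin{proof}
Take $P$ to be the product of $Z$ with a torus of large dimension, and $\cL_P$ the pullback of $\cL$. Let $v(z)$ be the zero covector at $(z,0)$. We first construct the bundle $C$, and then integrate it.

\emph{Step 1.} Let $(\nu_0,h)$ be as in Lemma \ref{hermitian}. Put $T_0=TZ\oplus(\nu_0)_\R$, so that $T_0\otimes\C=T_\C Z\oplus\nu_0\oplus\bar\nu_0$. Let $j:T_0\to TX$ be the real map which is the inclusion on $TZ$ and sends $(x,e)\in\nu_0$ to the horizontal vector $(x,0)$. Extend $F$ to a real two-form $F_0$ on $T_0$ by
\[F_0(u,w)=-i\omega(u,jw),\qquad F_0(w,w')=0,\qquad F_0(w,\bar w')=2i\,h(w,w')\]
for $u\in T_\C Z$ and $w,w'\in\nu_0$. On $T_\C Z\oplus\nu_0$, the form $F_0+ij^*\omega$ is then the pullback of $\Omega$.

Let $T_1$ be the kernel of the surjection $x\circ j:T_0\to TM$. We claim that $F_0$ is nondegenerate on $T_1$. Let $t=u+w+\bar w'$ lie in the kernel of $F_0$ on $T_1\otimes\C$. Then
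\begin{equation}\label{kernel}
F_0(t,\cdot)=\omega(\zeta,j\,\cdot)
\end{equation}
for some vertical vector $\zeta$. Write $u=u_1+u_2$ with $u_1\in l$ and $u_2\in\bar l$, and put $t_1=u_1+jw$ and $t_2=u_2+j\bar w'$. Evaluating (\ref{kernel}) on $T_\C Z$ gives
\[i(t_2-t_1)-\zeta\in(T_\C Z)^\omega=l\cap\bar l.\]
By changing the decomposition of $u$, we may assume that $\zeta=i(t_2-t_1)$. Since $t_1+t_2=jt$ is also vertical, both $t_1$ and $t_2$ are vertical. In particular $w=-(x(u_1),e)$ for some $e$.

Now evaluate (\ref{kernel}) on $\bar w''$, where $w''=(x'',e'')\in\nu_0$. This gives
\[i\omega(u_1+u_2,j\bar w'')+2i\,h(w,w'')=i\omega(u_2-u_1,j\bar w''),\]
that is, $h(-w,w'')=p(u_1)(\bar x'')$. By Lemma \ref{hermitian}, $u_1=0$ and $w=0$. The same argument applied to $\bar t$ gives $u_2=0$ and $w'=0$. This proves the claim.

\emph{Step 2.} Embed $(\nu_0)_\R$ in the tangent space of the torus, so that $T_0\subset TP$. The form $F_0-F_P$ on $T_0$ vanishes on $TZ\times TZ$. It can therefore be written as $\eta(t)(t')-\eta(t')(t)$, for a map $\eta:T_0\to T^*P$ vanishing on $TZ$. The map $\iota:T_0\to TY$ given by $\iota(t)=(t,\eta(t))$ extends $dv$ and satisfies $\iota^*\omega_Y=F_0$.

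Let $T_2$ be the symplectic complement of $\iota(T_1)$ in $TY$. Choose a Lagrangian subbundle $\nu_1\subset T_2\otimes\C$ complementary to $\bar\nu_1$. For $e\in\nu_1$, the form $\omega_Y(e,\iota\,\cdot)$ vanishes on $T_1$, so it equals $-i\omega(\zeta(e),j\,\cdot)$ for a unique vertical vector $\zeta(e)$. Define subbundles of $T_\C S|_Z$ by
\[L=(j,\iota)(\nu_0)\oplus\{(\zeta(e),e):e\in\nu_1\},\qquad C=T_\C Z\oplus L.\]
By construction, $\Omega_S|_C$ is the pullback of $\Omega$ under $C\to T_\C Z$. Moreover $TW|_Z\cong T_0\oplus T_2$, so $T_\C Z\oplus L\oplus\bar L$ projects isomorphically onto $T_\C W$. Hence $L$ has rank $r$, and $C$ has codimension $n+r$.

\emph{Step 3.} We work with Taylor series along $Z$ of complex functions on $S$. Choose a tubular neighborhood of $Z$ in $S$, with projection $\mathrm{pr}$, whose complexified normal bundle contains $L$. The fiberwise linear functions vanishing on $L$ generate an ideal $\cJ_0$, which defines a formal submanifold $C_0$.

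The closed form $(\Omega_S-\mathrm{pr}^*\Omega)|_{C_0}$ vanishes at the points of $Z$. By the radial homotopy formula, it has a primitive vanishing to second order along $Z$. Extend this primitive to a formal one-form $\beta$ on $S$ which also vanishes to second order. Then $\Omega_S-d\beta$ restricts to $\mathrm{pr}^*\Omega$ on $C_0$. The kernel of this restriction is a bundle of rank $n+r$, the codimension of $C_0$. So $\cJ_0$ is closed under the Poisson bracket of $\Omega_S-d\beta$.

The Moser vector field for the path $\Omega_S-t\,d\beta$ vanishes to second order along $Z$. Its flow is therefore a well-defined automorphism of the ring of Taylor series, equal to the identity to first order. It carries $\cJ_0$ to an ideal $\cJ$ which is closed under the Poisson bracket of $\Omega_S$ and has tangent bundle $C$ along $Z$.

Since $C$ injects into $T_\C W$, the formal implicit function theorem shows that $\cJ$ is locally generated by series $\theta_j-p_j$ and $s_1,\dots,s_r$, with $\theta_j$ and $s_a$ independent of $p$. A partition of unity makes $\theta$ global, and makes $s$ a global section of $\nu=T_\C W/C$, pulled back along $P\to Z$. Realize $\theta$ and $s$ by smooth sections, using Borel's lemma. The section $s$ vanishes transversally on $Z$, because $C+\bar C$ projects onto $T_\C W$.

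The expressions (\ref{firstclass}) now lie in $(s)$ up to functions which are flat along $Z$. Such a function $f$ also lies in $(s)$, since $f=\sum s_a(\bar s_af/|s|^2)$.
\end{proof}

\section{Construction of the formal superconnection}\label{formal}

Fix a model of $\B$, with $U$ relatively compact. Fix also a line bundle $\cN$ on $P$, which we call the \emph{twist}. We put $\hbar=1/k$, and refer to \cite{Zw} for the semiclassical calculus.

\subsection{Symbols}
Semiclassical pseudodifferential operators on sections of $\cL_P^k$ are defined in local trivializations by Weyl quantization, with $\eta+A$ as canonical momentum. We let them depend smoothly on $x\in M$. Their formal symbols form a sheaf of algebras $\Psi$ on $W$. It is locally isomorphic to $C^\infty[[\hbar]]$ with the Moyal product, and $\hbar^{-1}[f,g]=\{f,g\}+O(\hbar)$.

The graded bundle $E=\cN\otimes\Lambda^\bullet\nu$ defines a locally free right $\Psi$-module. Its endomorphisms are the symbols of operators on $\cL_P^k\otimes E$. In a local frame of $\nu$, let $c^a$ denote exterior multiplication, of degree $1$, and let $b_a$ denote $\hbar$ times contraction, of degree $-1$. Let $\cA$ be the sheaf of algebras generated by scalar symbols and the $dx^j$, $c^a$, $b_a$. It does not depend on the frame. Indeed, for a change of frame $g(y)$, each $\hbar^{|\alpha|}(\Lambda g)^{-1}\partial_y^\alpha(\Lambda g)$ is a polynomial in $c$, $b$ and $\hbar$.

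The quotient $\cP=\cA/\hbar\cA$ is graded commutative, with Poisson bracket induced by $\hbar^{-1}[\ ,\ ]$. Locally $\cP=C^\infty\otimes\Lambda[dx,c,b]$, and $\{b_a,c^{a'}\}=\delta_a^{a'}$. We may filter $\cP$ by the number of factors $b$, or by the number of factors $dx$ and $c$. In both cases the associated graded consists of the sections of $\Lambda(T_\C^*M\oplus\nu)\otimes\Lambda\nu^\vee$. It carries the Koszul differential $\kappa=\sum s_a\,\partial/\partial b_a$.

The complex $(C^\infty(U;\Lambda\nu^\vee),\kappa)$ is a resolution of $C^\infty(U)/(s)$. On sections which are flat along $Z$, it is contracted by $\bar s/|s|^2$. On Taylor series along $Z$, it is the Koszul complex of part of a coordinate system.

\subsection{The BFV complex}

\begin{proposition}\label{bfv}
There is a $Q_0\in\cP^1(U)$, equal to $\theta+\sum s_ac^a$ modulo the $b_a$, with $d_MQ_0+\frac12\{Q_0,Q_0\}=0$. For any such $Q_0$, the differential $\delta=d_M+\{Q_0,\cdot\}$ satisfies
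\[H^\bullet(\cP(U),\delta)\cong H^\bullet(\B).\]
\end{proposition}
\begin{proof}
Start with any lift $Q_0$ of $\theta+\sum s_ac^a$, and put $R=d_MQ_0+\frac12\{Q_0,Q_0\}$. Let $R_j$ be the lowest term of $R$, of degree $j$ in $b$. If $j=0$, then $R_j\in(s)$ by (\ref{firstclass}). If $j>0$, the identity $d_MR+\{Q_0,R\}=0$ gives $\kappa R_j=0$. In both cases $R_j=\kappa Q'$, with $Q'$ of degree $j+1$ in $b$. Subtracting a lift of $Q'$ from $Q_0$ raises $j$. After finitely many steps, $R=0$.

The ideal generated by the $s_a$ and $b_a$ is preserved by $\delta$. It is acyclic: for the filtration by the number of factors $dx$ and $c$, the graded differential is $\kappa$, which is exact on this ideal. The quotient is the algebra of sections of $\Lambda K^\vee$ over the formal manifold with function ring $C^\infty(U)/(s)$. On functions, $\delta$ acts by differentiation along $K$. Since $\delta$ is a derivation of square zero, it is the Lie algebroid differential of the distribution $K$.

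By Lemma \ref{K}, restriction to $Z$ maps this quotient onto $C^\infty(\Lambda l^\vee)$. The kernel $I$ is generated by the functions vanishing on $Z$ and their differentials. Since $K+T_\C Z=\ker ds$, there is a section $\xi$ of $K$ which vanishes on $Z$ and whose linearization on $\ker ds/T_\C Z$ is the identity. Contraction with $\xi$ takes values in $I$, and $[\delta,\iota_\xi]$ acts on $I^j/I^{j+1}$ as multiplication by $j$. The filtration is complete, so $[\delta,\iota_\xi]$ is invertible on $I$. Hence $I$ is acyclic.
\end{proof}

\begin{corollary}\label{qbfv}
If $H^2(\B)=0$, then $Q_0$ lifts to $Q\in\cA^1(U)$ with $(\hbar d_M+Q)^2=0$.
\end{corollary}
\begin{proof}
Suppose that a lift satisfies $(\hbar d_M+Q)^2=\hbar^{j+1}R$ with $j\ge1$. The Bianchi identity gives $\delta R=0$ modulo $\hbar$, so $R=\delta Q'$ modulo $\hbar$ for some $Q'$. Replacing $Q$ by $Q-\hbar^jQ'$ raises $j$.
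\end{proof}

Since $b_a=O(\hbar)$ as an endomorphism of $E$, the ordinary principal symbol of $Q$ is $\theta+s\wedge$. In particular, the component of $Q$ of form degree zero makes $E$ a complex which is exact away from $Z$.

\subsection{Extension to all of $W$}
On any open subset of $W$, locally free $\Psi$-modules of finite rank are images of idempotent matrices, and surjections between them split. This follows from the same facts for vector bundles, by lifting order by order in $\hbar$.

\begin{proposition}\label{extension}
Let $Q$ be as in Corollary \ref{qbfv}. There are an idempotent graded matrix $e$ over $\Psi(W)$, and an operator $\bD=\hbar\,e\,d_M\,e+\tilde Q$ of degree one on forms with values in $\operatorname{im}e$, such that $\bD^2=0$ and the following hold after shrinking $U$.
\begin{enumerate}
\item Outside a compact set, $e$ and $\tilde Q$ are constant matrices.
\item The component $\partial$ of $\bD$ of form degree zero is exact on $W\setminus Z$.
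\item Over $U$, the pair $(\operatorname{im}e,\bD)$ is the direct sum of $(E,\hbar d_M+Q)$ and a second summand on which $\partial$ is exact everywhere.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $G$ be a locally free module on $U$, with a connection $\nabla^G$ in the directions of $M$. The complex $G\xrightarrow{1}G$ carries an operator of square zero whose components are $1$, $\hbar\nabla^G$ and $-(\hbar\nabla^G)^2$. We call this an elementary complex.

Adding elementary complexes to $E$, starting from the top degree, we make all terms of positive degree free. On $U\setminus Z$ the resulting complex is split exact, so the kernels of $\partial$ are stably free. Adding free elementary complexes makes them free. Over $U\setminus Z$, the complex is then isomorphic to a constant exact complex of free modules. We use this isomorphism to glue it to the same constant complex over $W\setminus Z$.

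On $U\setminus Z$ we now have two operators of square zero extending $\partial$: the given one $\bD_1$, and the constant one $\bD_2=\hbar d_M+\partial$. Let $\gamma$ be a contraction of $\partial$. Then $g=\bD_2\gamma+\gamma\bD_1$ is linear over forms, and satisfies $\bD_2g=g\bD_1$. Also $g-1$ has positive form degree, so it is nilpotent.

Cut off $g-1$ to get an invertible $\tilde g$ which equals $1$ near $Z$ and equals $g$ outside a compact subset of $U$. Define $\bD$ to be $\tilde g\bD_1\tilde g^{-1}$ on $U$, and $\bD_2$ elsewhere. The glued modules are trivialized outside a compact set, so they are images of idempotents which are constant outside a compact set.
\end{proof}

We record a consequence of properties (1)--(3).

\begin{lemma}\label{cutoff}
For each neighborhood $U_0\subset U$ of $Z$, there are endomorphisms $\rho$ and $\tau$, of degrees $0$ and $-1$, with
\[1-\rho=[\bD,\tau].\]
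Here $\rho$ is an endomorphism of the summand $E$ with compact support in $U_0$, and $\tau$ is constant outside a compact set which does not depend on $U_0$.
\end{lemma}
\begin{proof}
Choose $\partial^\dagger$ whose principal symbol is adjoint to that of $\partial$. We may take it constant outside a compact set, and block diagonal near $Z$. On $W\setminus Z$ put
\[\gamma=\partial^\dagger(\partial\partial^\dagger+\partial^\dagger\partial)^{-1},\qquad \tau_0=\gamma\,[\bD,\gamma]^{-1}.\]
This makes sense because $[\bD,\gamma]-1$ is nilpotent. Since $[\bD,\gamma]$ commutes with $\bD$, we have $[\bD,\tau_0]=1$. The second block of $\tau_0$ extends across $Z$. We obtain $\tau$ by multiplying the first block by $1-\chi$, where $\chi$ equals $1$ near $Z$ and has small support in $U_0$.
\end{proof}

\section{Endomorphisms and Lie algebroid cohomology}\label{analysis}

\subsection{Tempered families}
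Choose a metric on $P$, and a number $R_0$ such that $W_0=\{|\eta|^2<R_0\}$ contains the closure of $U$ and the compact sets above. Let $H_k\subset L^2(P;\cL_P^k)$ be the spectral subspace of $\hbar^2\nabla^*\nabla$ for the interval $[0,R_0]$. Its dimension is $O(k^N)$.

A sequence of operator-valued forms on $M$ is \emph{tempered} if each of its $C^j$ norms is bounded by a power of $k$. It is \emph{negligible} if each of these norms is $O(k^{-\infty})$. For operators on $H_k$, these notions are the same for the operator and Hilbert--Schmidt norms. Throughout this section, $k$ may be restricted to any infinite set of integers.

If a symbol has compact support in $W_0$, the functional calculus shows that its quantization agrees with its compression to $H_k$, up to a negligible error. We let constant matrices act on sums of copies of $H_k$ in the obvious way. By Borel summation, $e$ then gives an operator which is idempotent up to a negligible error. Its Riesz projector $e_k$ defines a graded vector bundle $V_k$ of finite rank on $M$. In the same way, $\hbar^{-1}\bD$ gives a superconnection $\bA_k$ on $V_k$, with tempered coefficients and negligible curvature.

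\begin{definition}
Let $\cE$ be the space of tempered sequences in $\Omega^\bullet(M;\End V_k)$, modulo negligible ones. It is a complex, with differential $D=[\bA_k,\cdot]$. Let $\cS\subset\cE$ be the subcomplex of sequences of the form $k^j\Op(a_k)$, where the symbols $a_k$ are bounded in $C^\infty$ and supported in a fixed compact subset of $W_0$.
\end{definition}

An element of $\cE$ may oscillate on any polynomial scale, and need not be pseudolocal. The next result says that this makes no difference in cohomology.

\subsection{A regularity theorem}

\begin{proposition}\label{regularity}
If $a\in\cE$ and $Da\in\cS$, then $a\in\cS+D\cE$. Equivalently, the inclusion $\cS\subset\cE$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
We modify $a$ by elements of $\cS+D\cE$ in three steps. All equalities are modulo negligible terms.

\emph{Step 1: localization near $Z$.} Take $\rho$ and $\tau$ from Lemma \ref{cutoff}, with $U_0$ small. We have $(1-\rho)a=\hbar D(\tau a)+\hbar\tau Da$, and $\tau Da\in\cS$. A similar formula holds on the right. So we may replace $a$ by $\rho a\rho$. Now $a$ is a family of operators on $\cL_P^k\otimes E$, microlocalized in $U_0$ on both sides, and $\hbar Da=\hbar d_Ma+[Q,a]$.

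\emph{Step 2: localization near the diagonal.} Regard the kernel of $a$ as a tempered family of sections over $M\times P\times P$. On such kernels, $\hbar D$ is a semiclassical pseudodifferential operator. Write points of the phase space as $(x,\xi;w,w')\in T^*M\times Y\times Y$. The principal symbol of $\hbar D$ is the differential of a tensor product of three Koszul complexes, those of
\[i\xi+\theta(x,w)-\theta(x,w'),\qquad s(x,w),\qquad s(x,w').\]
Let $D^\dagger$ be the formal adjoint of $D$ on kernels. The operator $\Box=\hbar^2(DD^\dagger+D^\dagger D)$ commutes with $D$, and has scalar principal symbol
\begin{equation}\label{symbol}
|i\xi+\theta(x,w)-\theta(x,w')|^2+|s(x,w)|^2+|s(x,w')|^2.
\end{equation}

Suppose that (\ref{symbol}) vanishes. Then $(x,w)$ and $(x,w')$ lie in $Z$, where $\theta$ is real. Hence $\xi=0$, and the two points have the same image in $T^*M$. Since $Z$ is \emph{embedded} in $T^*M$, they coincide. So the zero set of (\ref{symbol}) is a diagonal copy $Z_\Delta$ of $Z$. For $w,w'$ in a compact set, $\Box$ is also elliptic as $|\xi|\to\infty$.

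Let $G$ be a microlocal inverse of $\Box$ away from $Z_\Delta$. It commutes microlocally with $D$. Let $\psi$ be a microlocal cutoff which equals $1$ near $Z_\Delta$ and has small support, and put $T=\hbar^2D^\dagger G(1-\psi)$. Then $1-DT-TD$ is microsupported in the support of $\psi$.

Kernels of elements of $\cS$ are Lagrangian distributions associated with $\{\xi=0,\ w=w'\}$, so $T$ preserves $\cS$. We may therefore replace $a$ by $a-DTa-TDa$. Its semiclassical wavefront set now lies in as small a neighborhood of $Z_\Delta$ as we wish.

\emph{Step 3: regularity on the diagonal.} Cover $Z$ by finitely many coordinate balls in $U$, over which the bundles are trivialized and $K+\bar K=T_\C W$. We fix these balls before making the choices in Steps 1 and 2.

In such a ball, we identify $a$ with its Weyl symbol. This is a tempered sequence of functions of $(x,w)$ with values in $\Lambda[dx,c,b]$. We call such a sequence \emph{regular} on an open set if, for some $j$, the sequence $k^{-j}a$ is bounded in $C^\infty$ there. Let $\zeta$ be the ordinary frequency variable dual to $(x,w)$. The passage from kernels to Weyl symbols identifies $\hbar\zeta$ linearly with $(\xi,w-w')$. By Step 2, we may assume that $a$ is negligible at distance more than $\epsilon$ from $Z$, and contains only frequencies $|\zeta|\le\epsilon/\hbar$. Here $\epsilon>0$ is as small as we wish.

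Left and right Moyal multiplication by a scalar symbol $f$ are ordinary pseudodifferential operators $L_f$ and $R_f$. Their Weyl symbols are $f(x,w\pm\frac12\hbar J\zeta)$, where $J$ is the symplectic matrix acting on the $w$-components of $\zeta$. On the region $|\zeta|\le3\epsilon/\hbar$, these symbols are bounded in the H\"ormander class $S^0_{1,0}$, uniformly in $k$. The symbol of $\hbar^{-1}(L_f-R_f)$ is bounded in $S^1_{1,0}$ there, and differs from that of $\{f,\cdot\}$ by $O(\epsilon|\zeta|)$.

The graded commutator of two monomials in $dx,c,b$ is divisible by $\hbar$ in $\cA$. It follows that on this region the symbol of $D=d_M+\hbar^{-1}[Q,\cdot]$ is bounded in $S^1_{1,0}$, and equals
\[\sigma(\delta)(\zeta)+O(\epsilon|\zeta|)+O(1).\]
Here $\sigma(\delta)$ is the principal symbol of the first-order differential operator $\delta$.

The symbol $\sigma(\delta)(\zeta)$ has square zero. It is exterior multiplication by $i\zeta|_K$, plus terms which raise the number of factors $b$. Since $K+\bar K=T_\C W$, we have $\zeta|_K\neq0$ for real $\zeta\ne0$. Hence $\sigma(\delta)(\zeta)$ is exact.

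Let $\tilde D$ be obtained by interpolating between $D$ on $|\zeta|\le2\epsilon/\hbar$ and $\delta$ on $|\zeta|\ge3\epsilon/\hbar$. For small $\epsilon$, the operator $\tilde\Box=\tilde D\tilde D^*+\tilde D^*\tilde D$ is elliptic in the ordinary sense, uniformly in $k$. It has a parametrix $\tilde G$ with uniformly smoothing remainders.

A uniformly smoothing operator sends tempered sequences to regular ones. All these operators preserve the frequency condition $|\zeta|\le\epsilon/\hbar$. On sequences satisfying this condition, $\tilde D=D$ and $\tilde D^2=0$.

Put $u=\tilde Ga$. Then $\tilde\Box u-a$ is regular on a slightly smaller ball. Since $Da$ is regular, so is $\tilde\Box Du=D\tilde\Box u$. Applying the parametrix shows that $Du$ is regular. Therefore
\[a-D\tilde D^*u=(a-\tilde\Box u)+\tilde D^*Du\]
is regular. Replace $a$ by $a-D(\phi\tilde D^*u)$, where $\phi$ is a cutoff function in the ball. The new $a$ is regular where $\phi=1$. By pseudolocality, it remains regular wherever it was regular before, and its wavefront set grows only within the diagonal.

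Regularity on an open set in one chart implies regularity in any other chart, after shrinking that set by $O(\epsilon)$. Indeed, up to such a shrinking, it says that $\chi a\chi\in\cS$ for symbols $\chi$ with small support in the set. So, for $\epsilon$ small compared with the fixed cover, we can apply the procedure to each ball in turn. The result is regular everywhere and has compact support in $U$. It therefore lies in $\cS$.
\end{proof}

\subsection{The cohomology of the tempered complex}
Let $\cA_{\mathrm{bd}}$ be the space of sequences of symbols on $U$ whose coefficients, with respect to the monomials in $dx,c,b$, are locally bounded in $C^\infty$, modulo $O(k^{-\infty})$. Products and changes of chart are defined by their asymptotic expansions. The quotient $\cA_{\mathrm{bd}}/\hbar\cA_{\mathrm{bd}}$ consists of bounded sequences in $\cP(U)$ modulo $O(\hbar)$, and $D$ induces $\delta$ on it.

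Put $\cT=\cA_{\mathrm{bd}}[\hbar^{-1}]$. The map $a\mapsto\Op(\rho a\rho)$ is a chain map $\cT\to\cS$. Restriction to the summand $E$ over $U$ is a chain map in the other direction. By Lemma \ref{cutoff}, these are homotopy inverse to each other. Proposition \ref{regularity} therefore gives
\begin{equation}\label{ET}
H^\bullet(\cE)\cong H^\bullet(\cT),
\end{equation}
as modules over the ring of polynomially bounded sequences of scalars.

Write $n_q=\dim H^q(\B)$. The complex $\cP(U)$ consists of Fr\'echet spaces and has finite-dimensional cohomology, so $\delta$ has closed range. Fix $f_1,\dots,f_{n_q}\in\cA^q(U)$ whose reductions are cocycles giving a basis of cohomology. Fix a continuous linear map $\mu:\cP^q(U)\to\C^{n_q}$ which vanishes on coboundaries and is dual to this basis. We apply $\mu$ to elements of $\cA_{\mathrm{bd}}$ by choosing representatives of their reductions modulo $\hbar$.

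\begin{lemma}\label{lifting}
If $a\in\cA_{\mathrm{bd}}^q$ and $Da\in\hbar\cA_{\mathrm{bd}}$, then
\[a=Du+\sum\mu_i(a)f_i+\hbar a'\]
for some $u,a'\in\cA_{\mathrm{bd}}$.
\end{lemma}
\begin{proof}
Bounded subsets of $\cP(U)$ are relatively compact, and compact sets lift along surjections of Fr\'echet spaces. So every bounded sequence of coboundaries has a bounded sequence of primitives.

Represent the reduction of $a$ by a bounded sequence $a_k$. Then $\delta a_k=\hbar\,\delta g_k$, with $g_k$ bounded. The cocycle $a_k-\hbar g_k$ differs from $\sum\mu_i(a_k-\hbar g_k)f_i$ by a bounded sequence of coboundaries, which gives the result.
\end{proof}

\begin{proposition}\label{generators}
\begin{enumerate}
\item After passing to a subsequence of levels, $H^q(\cT)$ is generated by at most $n_q$ elements.
\item Suppose that $H^2(\B)=0$ and $q\in\{0,1\}$. Then the $f_i$ can be chosen with $Df_i=0$. For any sequence of unit vectors $t(k)\in\C^{n_q}$, the class of $\sum t_if_i$ in $H^q(\cT)$ is nonzero.
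\end{enumerate}
\end{proposition}
\begin{proof}
Consider all tuples $z_1,\dots,z_j$ of cocycles in $\cA^q_{\mathrm{bd}}$, with $0\le j\le n_q$, defined along some subsequence. Let $\gamma$ be the supremum of the numbers $\gamma'$ for which some tuple satisfies
\[k^{j/2}\,|\mu(z_1)\wedge\dots\wedge\mu(z_j)|\ge k^{\gamma'}\]
along its subsequence. Then $0\le\gamma\le n_q/2$. Fix a tuple and a subsequence for which this holds with $\gamma'>\gamma-1/8$.

Let $a$ be any bounded cocycle, and let $\sum t_i\mu(z_i)$ be the orthogonal projection of $\mu(a)$ onto the span of the $\mu(z_i)$. Comparing with the tuple in which $a$ replaces $z_i$, Cramer's rule gives $|t_i|\le k^{1/8}$ for large $k$. Comparing with the tuple to which $a$ is appended gives $|\mu(a)-\sum t_i\mu(z_i)|\le k^{-3/8}$. Applying Lemma \ref{lifting} to the bounded cocycle $\hbar^{1/8}(a-\sum t_iz_i)$, we obtain
\[a=\sum t_iz_i+D(\hbar^{-1/8}u)+\hbar^{3/8}a',\]
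where $u$ is bounded and $a'$ is a bounded cocycle. We repeat this with $a'$, and sum the resulting series asymptotically. This proves (1).

For (2), we take $f_1=1$ when $q=0$. When $q=1$, the obstructions to making $f_i$ closed, order by order in $\hbar$, lie in $H^2(\B)=0$.

Suppose that $\sum t_if_i=D(\hbar^{-j}u)$, with $u$ bounded and $j\ge1$. Then $Du\in\hbar\cA_{\mathrm{bd}}$. The group $H^{q-1}(\B)$ is either zero or spanned by the $D$-closed element $1$. So Lemma \ref{lifting} shows that $u$ is a $D$-cocycle modulo $\hbar\cA_{\mathrm{bd}}$, and we can lower $j$ by one. When $j=0$, applying $\mu$ gives $t=O(\hbar)$, which is a contradiction.
\end{proof}

\subsection{Small eigenvalues}
We now return to fixed levels. Give $\Omega^\bullet(M;\End V_k)$ the $L^2$ Hilbert--Schmidt inner product, and put $\Delta_k=DD^*+D^*D$. This operator preserves total degree. It is a connection Laplacian plus lower order terms, and all coefficients are tempered. The usual elliptic estimates for Sobolev norms therefore hold with polynomial constants:
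\begin{equation}\label{elliptic}
\|u\|_{j+2}\le k^{C_j}\big(\|\Delta_ku\|_j+\|u\|_0\big).
\end{equation}

\begin{corollary}\label{gap}
There is a constant $C$ such that, for all large $k$ and all $q$, the operator $\Delta_k$ has at most $n_q$ eigenvalues below $k^{-C}$ in degree $q$. The same holds after any negligible change of $\bA_k$.
\end{corollary}
\begin{proof}
Only finitely many degrees occur. If the statement fails in degree $q$, then along a subsequence there are $n_q+1$ orthonormal eigenforms $a_i$ whose eigenvalues are $O(k^{-\infty})$. They are tempered by (\ref{elliptic}). The forms $Da_i$ and $D^*a_i$ are $O(k^{-\infty})$ in $L^2$, and hence negligible by interpolation.

By (\ref{ET}) and Proposition \ref{generators}, along a further subsequence their classes are combinations of $n_q$ generators. So there are unit vectors $t(k)\in\C^{n_q+1}$ such that $a=\sum t_ia_i$ equals $Du$ in $\cE$, with $u$ tempered. But then
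\[1=\|a\|_0^2=\langle u,D^*a\rangle+O(k^{-\infty})=O(k^{-\infty}),\]
which is absurd. A negligible change of $\bA_k$ affects neither $\cE$ nor this argument.
\end{proof}

\section{Exact flatness and its consequences}\label{proofs}

\begin{definition}\label{defquant}
A \emph{quantization} of $\B$ is a sequence of flat superconnections $(V_k,\bA_k+\alpha_k)$, defined for large $k$, where $\alpha_k$ is negligible. Here $(V_k,\bA_k)$ is obtained as in \S\ref{analysis} from a model of $\B$, a twist, an element $Q$ as in Corollary \ref{qbfv}, and an extension as in Proposition \ref{extension}.
\end{definition}

\subsection{Removing the curvature}

\begin{proposition}\label{newton}
If $H^2(\B)=0$, there is a negligible $\alpha_k$ of degree one with $(\bA_k+\alpha_k)^2=0$ for large $k$.
\end{proposition}
\begin{proof}
Let $R=\bA_k^2$. For $u$ of degree two, put $\alpha=D^*u$ and $D_\alpha=D+\ad\alpha$. Let $R_\alpha=R+D\alpha+\alpha^2$ be the curvature of $\bA_k+\alpha$. We solve
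\begin{equation}\label{MC}
R_\alpha+D_\alpha^*D_\alpha u=0.
\end{equation}
This equation reads $\Delta_ku+R+\Phi(u)=0$, where
\[\Phi(u)=\alpha^2+(\ad\alpha)^*Du+D^*[\alpha,u]+(\ad\alpha)^*[\alpha,u].\]

Fix $j>n/2+1$. The map $\Phi$ is a sum of quadratic and cubic maps from the Sobolev space of order $j+2$ to that of order $j$. Their norms are bounded by a power of $k$. By Corollary \ref{gap} and (\ref{elliptic}), the inverse of $\Delta_k$ in degree two maps in the other direction, also with norm bounded by a power of $k$.

Since $R$ is negligible, the map $u\mapsto-\Delta_k^{-1}(R+\Phi(u))$ is a contraction of the ball $\|u\|_{j+2}\le k^{-C'}$, for $C'$ large and then $k$ large. Its fixed point has norm $O(k^{-\infty})$. It is smooth, because (\ref{MC}) is a quasilinear equation which is elliptic for such small $u$. By uniqueness, the fixed points for different $j$ agree for large $k$. Hence $u$ and $\alpha$ are negligible.

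Finally, the Bianchi identity $D_\alpha R_\alpha=0$ and equation (\ref{MC}) give
\[\|R_\alpha\|_0^2=-\langle D_\alpha R_\alpha,D_\alpha u\rangle=0.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}
A quantization exists by Proposition \ref{modelexists}, Corollary \ref{qbfv}, and Propositions \ref{extension} and \ref{newton}. Now let $(V_k)$ be any quantization. From here on, $D$ and $\Delta_k$ refer to its flat superconnection.

\emph{Endomorphisms.} The inequality in (1) follows from Hodge theory and Corollary \ref{gap}. It is an equality for $q<0$ and for $q=2$, where $n_q=0$.

Suppose that the identity of $V_k$ is exact for infinitely many $k$. The spectral gap in degree $-1$ shows that it has a tempered primitive, namely $\Delta_k^{-1}D^*1$. This contradicts (\ref{ET}) and Proposition \ref{generators}(2). Thus $\Ext^0(V_k,V_k)=\C$, and all nonzero eigenvalues in degree zero are at least $k^{-C}$.

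In degree one, let $a_i$ be tempered forms representing the classes of the $f_i$ under (\ref{ET}). Then $Da_i$ is negligible. By the gap in degree two, subtracting the negligible forms $D^*\Delta_k^{-1}Da_i$ makes them closed. Suppose that some unit combination of them is exact for infinitely many $k$. The gap in degree zero gives it a tempered primitive, again contradicting Proposition \ref{generators}(2). This proves (1).

\emph{Euler characteristic.} The Euler characteristic of the fiber at $x$ is the supertrace of $e_k(x)$. The constant value $e_\infty$ of $e$ at infinity has supertrace zero. So we must compute the supertrace of the quantization of $e(x)-e_\infty$, which has compact support in $Y$. The semiclassical form of the Atiyah--Singer theorem for operators on $\cL_P^k$ \cite{Fe,NT} says that this is
\[\int_Y\mathrm{ch}\big([e(x)]-[e_\infty]\big)\,e^{kc_1(\cL_P)}\hat A(Y)+O(k^{-\infty}).\]

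By Proposition \ref{extension}, the graded $K$-theory class here is that of the Koszul complex $(\cN\otimes\Lambda\nu,\,s(x,\cdot)\wedge)$. The section $s(x,\cdot)$ vanishes transversally on $\Sigma$, with normal bundle $\nu$. The Thom isomorphism turns the integral into the one in (2), with
\begin{equation}\label{c}
c=c_1(\nu)+2c_1(\cN).
\end{equation}
That integral is a polynomial in $k$ with rational coefficients, and the Euler characteristic is an integer. So the error vanishes for large $k$.

\emph{Disjoint supports.} Apply Steps 1 and 2 of the proof of Proposition \ref{regularity} to a tempered cocycle with values in $\Hom(V_k,V_k')$. The symbol (\ref{symbol}) now involves one point of each of the two models. It vanishes only at pairs of points of $Z$ and $Z'$ with the same image in $T^*M$, and there are none. So we may take $\psi=0$, and the tempered complex is acyclic. The proof of Corollary \ref{gap} then shows that there are no harmonic forms for large $k$. This proves (3).

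\emph{Hamiltonian isotopies.} Let $\varphi=\varphi_1$, where $\varphi_t$ is the flow of $H_t$. As $Z$ is compact, we may assume that $H_t$ has compact support. Choose a surjective smooth function $f:S^3\to[0,1]$. The time-one flow of $f(\sigma)H_{tf(\sigma)}$ on $T^*M\times T^*S^3$ preserves the point $\sigma\in S^3$, and acts on $T^*M$ by $\varphi_{f(\sigma)}$.

Let $\hat\B$ be the image under this flow of the product of $\B$ with the zero section of $T^*S^3$. It is stably graded, and $H^2(\hat\B)=0$ by the K\"unneth formula. So it has a quantization $(\hat V_k)$ on $M\times S^3$.

The support of $\hat\B$ submerses onto $S^3$. Hence restricting its model to $M\times\{\sigma\}$ gives a model of $\varphi_{f(\sigma)}(\B)$. The remaining data in Definition \ref{defquant} restrict as well. So $\hat V_k|_{M\times\{\sigma\}}$ is a quantization of $\varphi_{f(\sigma)}(\B)$. These restrictions are homotopy equivalent for different $\sigma$, which completes the proof. \qed

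\subsection{Proof of Theorem \ref{rigid}}
Let $(V_k)$ be a quantization of $\B$. Since $\Ext^0(V_k,V_k)\neq0$, the spectral sequence (\ref{ss}) shows that the local system $\mathcal H$ is nonzero.

Suppose that $Z$ misses $T_x^*M$. Then $\partial$ is exact on all of $\{x\}\times Y$. Quantizing the contraction $\gamma$ from the proof of Lemma \ref{cutoff} gives an operator on the fiber of $V_k$ at $x$ whose commutator with the differential is $1+O(k^{-\infty})$. So this fiber is acyclic, which is a contradiction. A closed brane in $\R^{2n}=T^*\R^n\subset T^*S^n$ misses the fiber at infinity. This proves (1).

For (2), choose homotopy equivalent quantizations $(V_k)$ of $\B$ and $(V'_k)$ of $\varphi(\B)$. Then $\Ext^0(V_k,V_k')=\C$. By Theorem \ref{main}(3), the supports must meet.

Finally, suppose that $M$ is simply connected, so that $\mathcal H$ is constant. Let $j\le0$ be the lowest degree in which $\End\mathcal H$ is nonzero. By (\ref{ss}), $\Ext^j(V_k,V_k)$ is the fiber of $\End^j\mathcal H$. Theorem \ref{main}(1) then forces $j=0$, and shows that $\mathcal H$ has rank one.

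We apply this with the twists $\cN=(\det\nu)^t$, keeping the model fixed. By (\ref{c}), the polynomial
\[\int_\Sigma e^{kc_1(\cL)+(t+1/2)c_1(\nu)}\hat A(\Sigma)\]
takes the value $\pm1$ for each integer $t$ and all large $k$. It is therefore constant. Setting $k=0$ and $t=-1/2$ gives $\int_\Sigma\hat A(\Sigma)=\pm1$. Hence $\dim\Sigma=2m$ is divisible by $4$. If $n=3$, then $2m\le3$, so $m=0$. \qed

\section{Appendix}
\emph{Proof of Lemma \ref{hermitian}.}
We regard a Hermitian form as a real-valued function $h(x,e)$. Call $h$ \emph{good} for a maximal isotropic subbundle $l$ if the only solution of
\[\partial h/\partial\bar e=0,\qquad (x,\partial h/\partial\bar x)\in l\]
is $(x,e)=0$. This is the property we need.

A form which is good for $l\oplus\C^j$ is good for $l$, once $\C^j$ is counted among the variables $e$. So we may assume that $l$ itself is homotopic to the horizontal subbundle. For the horizontal subbundle, $h=|x|^2$ is good.

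The group $U(n,n)$ acts transitively on maximal isotropic subspaces. Hence $l$ is obtained from the horizontal subbundle by finitely many bundle automorphisms, each preserving the Hermitian form and uniformly close to the identity. It suffices to show that, if $h$ is good for $l$ and $g$ is such an automorphism, then $g(l)$ has a good form.

Write $(x',p')=g(x,p)$. Since $g$ is close to the identity, $x$ and $p'$ are linear functions of $(x',p)$. Preservation of the Hermitian form says that $\operatorname{Im}p'(\bar x')=\operatorname{Im}p(\bar x)$. Therefore
\[G(x',p)=(p'-p)(\bar x')+\bar p(x-x')\]
is real valued. It is a Hermitian form, with $\partial G/\partial\bar x'=p'-p$ and $\partial G/\partial\bar p=x-x'$.

Now treat $(p,x,e)$ as independent auxiliary variables, and put
\[h'(x';p,x,e)=h(x,e)+2\operatorname{Re}p(\bar x'-\bar x)+G(x',p).\]
The derivatives of $h'$ in the auxiliary variables vanish exactly when
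\[\partial h/\partial\bar e=0,\qquad p=\partial h/\partial\bar x,\qquad x=x'+\partial G/\partial\bar p.\]
In that case $(x',\partial h'/\partial\bar x')=g(x,p)$. If this vector lies in $g(l)$, then $(x,p)\in l$. Since $h$ is good, $x$, $e$ and $p$ vanish, and hence so does $x'$. Thus $h'$ is good for $g(l)$. \qed

\end{document}
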